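\documentclass[10pt,reqno]{amsproc}\usepackage{amsmath,amssymb,amsthm}

\newcommand{\irr}{\mathrm{Irr}}
\newcommand{\ccn}{\mathrm{ccn}}
\newcommand{\ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\HC}{\mathcal{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Covering Numbers of the Irreducible Characters of Finite Simple Groups of Lie Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\chi$ be a non-trivial irreducible character of a finite simple group $S$ of Lie type, and put $R=\log|S|/\log\chi(1)$. We show that the least $k$ for which $\chi^k$ contains every irreducible character of $S$ lies between $R-C$ and $R+C\sqrt R$, where $C$ is an absolute constant. The order of the term $\sqrt R$ is best possible. The same estimate holds for the diameter of the McKay graph of $\chi$, and we obtain the corresponding threshold for products of arbitrary irreducible characters.
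\end{abstract}

\maketitle

\section{Introduction}

For a character $\chi$ of a finite group $G$, write $c(\chi)\subseteq\irr(G)$ for its set of irreducible constituents. Following Arad, Chillag and Herzog \cite{ach}, the \emph{covering number} $\ccn(\chi;G)$ is the least $k\geq1$ with $c(\chi^k)=\irr(G)$, and $\ccn(G)$ is its maximum over the non-linear $\chi\in\irr(G)$. The \emph{McKay graph} $\mathcal M(G,\chi)$ has vertex set $\irr(G)$ and an arrow from $\alpha$ to each element of $c(\alpha\chi)$. Its diameter is at most $\ccn(\chi;G)$. Comparing degrees shows that
\[
\ccn(\chi;G)\geq \tfrac12R,\qquad\text{where } R=\frac{\log|G|}{\log\chi(1)}.
\]

Zisser \cite{zi} computed $\ccn(A_n)$ and Miller \cite{mi} computed $\ccn(S_n)$. Kundu and Velmurugan \cite{kv} took up the finer problem of finding the covering number of an individual character, and solved it for several two-row and hook characters of $S_n$. Their results show that the degree does not predict the answer: for $\chi_{(n-2,2)}$, $\chi_{(n-2,1^2)}$ and the self-conjugate hook, the ratio $\ccn(\chi;S_n)/R$ tends to $4/3$, $1$ and $1/2$ respectively.

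For simple groups, Liebeck, Shalev and Tiep \cite{lst1} conjectured that McKay diameters are $O(R)$. This was proved for groups of Lie type of bounded rank in \cite{lst1}, for $S_n$ by Sellke \cite{se}, for $A_n$ in \cite{lst2}, and for all groups of Lie type by Larsen and Tiep \cite[\S8.2]{lt}. These theorems give the covering number up to an unspecified constant factor. Our first result gives an asymptotic formula for every irreducible character of every simple group of Lie type. In contrast with $S_n$, it involves only the degree.

\begin{theorem}\label{T1}
There is an absolute constant $C$ with the following property. Let $S$ be a finite simple group of Lie type, let $\chi\in\irr(S)$ be non-trivial, and let $R=\log|S|/\log\chi(1)$. Then
\[
R-C\ \leq\ \diam\,\mathcal M(S,\chi)\ \leq\ \ccn(\chi;S)\ \leq\ R+C\sqrt R .
\]
If $S=\PSL_n(q)$, then $\ccn(\chi;S)\leq R+C$.
\end{theorem}

Thus $\ccn(\chi;S)\sim R$ along every sequence of characters whose covering numbers tend to infinity. The factors need not be equal: a product of small characters begins to cover $\irr(S)$ when its degree passes $|S|$.

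\begin{theorem}\label{T2}
There is an absolute constant $C$ with the following property. Let $S$ be a finite simple group of Lie type of rank $\ell$, and let $\Pi=\chi_1\cdots\chi_k$ be a product of non-trivial irreducible characters of $S$. Put $\Delta=\max_j\chi_j(1)$.
\begin{enumerate}
\item If $\Pi(1)\geq|S|^{1+C/\sqrt\ell}\Delta^C$, then $c(\Pi)=\irr(S)$. For $S=\PSL_n(q)$ it suffices that $\Pi(1)\geq|S|\Delta^C$.
\item If $\Pi(1)\leq|S|\Delta^{-C}$, then $\Pi$ does not contain a certain $\psi_0\in\irr(S)$, which depends only on $S$.
\end{enumerate}
\end{theorem}

The last theorem records the analogue of the results of Zisser and Miller, and shows that the error term in Theorem~\ref{T1} has the right order.

\begin{theorem}\label{T3}
\begin{enumerate}
\item Let $S$ be a simple classical group whose natural module has dimension $n$. Then $\ccn(S)=n+O(\sqrt n)$ if $S$ is linear, unitary, or symplectic in odd characteristic, and $\ccn(S)=n/2+O(\sqrt n)$ otherwise.
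\item There are pairs $(S,\chi)$ with $R\to\infty$ and $\diam\,\mathcal M(S,\chi)\geq R+\sqrt R-O(1)$.
\end{enumerate}
\end{theorem}

The bound of Larsen and Tiep comes from estimating $\sum_{g\neq1}|\chi(g)/\chi(1)|^k$. That sum cannot detect the threshold. For the smallest character of $\PSL_n(q)$ with $q$ large, the transvections alone keep it above $1$ until $k$ is about $2R$. We use \cite{lt} only when $R$ is bounded. Otherwise we compare $\chi$ with a permutation character, as is done for $S_n$ in \cite{kv,mi} and for classical groups in \cite{lst2}.

The comparison rests on the notion of rank due to Howe and Gurevich--Howe \cite{gh1}, and on the related notion of level of Guralnick, Larsen and Tiep \cite{glt1,glt2}. The agreement of these notions for $\GL_n(q)$ is known \cite{gh2,glt1}. For other classical groups in odd characteristic they have been compared through the theta correspondence by Pan \cite{pan}. We prove the statements we need directly, in all characteristics. The two main new steps are Proposition~\ref{perm}, which covers a classical group by about $n/2$ copies of its permutation character on vectors, and Lemma~\ref{induced}, which transfers covering from a large subgroup to the whole group.

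Sect.~2 collects background on classical groups. In Sect.~3 we study the permutation character on vectors and the rank of a character. Theorems~\ref{T1} and~\ref{T2} are proved in Sect.~4, and Theorem~\ref{T3} in Sect.~5.

\section{Basic results on ordinary representations of classical groups}

All constants, including implied ones, are absolute. Let $G$ be one of $\SL(V)$, $\mathrm{SU}(V)$, $\Sp(V)$, $\Omega(V)$, where $V$ has dimension $n$ over a field $F$ of characteristic $p$. We take $F=\mathbb F_{q^2}$ in the unitary case and $F=\mathbb F_q$ otherwise, and put $Q=|F|$. Characters of $S=G/Z(G)$ are viewed as characters of $G$, and we identify modules with their characters.

We call $G=\SL(V)$ the \emph{linear case} and the others the \emph{form case}. In the form case the sesquilinear form on $V$ is non-degenerate, $I(V)$ is the full isometry group, and the Witt index is at least $n/2-1$. For symplectic and unitary spaces, ``singular'' means isotropic. Put $\kappa=1$ in the linear case and $\kappa=\frac12$ in the form case, so that
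\begin{equation}\label{order}
\log_Q|S|=\kappa n^2+O(n).
\end{equation}

If a group $K$ acts linearly on $V$, then $K_T$ is the pointwise stabilizer of a subspace $T$, and $\pi_V$ is the permutation character on vectors. An irreducible $K$-module occurs in $\pi_V^t$ if and only if $K_T$ fixes a non-zero vector in it for some $T$ with $\dim T\leq t$.

\subsection{Unipotent subgroups}
Fix a non-trivial additive character $\mathbf e$ of $F$. For $A\leq W$, the maps $1+u$ with $u\in\Hom(W/A,A)$ form an abelian subgroup of $\SL(W)$. Its characters are $u\mapsto\mathbf e(\operatorname{tr}uj)$ with $j\in\Hom(A,W/A)$, and the \emph{rank} of such a character is the rank of $j$. Given a decomposition $W=A_1\oplus A_2\oplus\cdots$, we use the same language for the block subgroup $\Hom(A_2,A_1)$. We often use that if a character of a subgroup of an abelian group occurs in a module, then so does one of its extensions.

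In the form case, let $W=\langle e_1,\dots,e_a\rangle$ be totally singular. Write $V=(W\oplus W')\perp V_0$, where $W'=\langle f_1,\dots,f_a\rangle$ is totally singular and dual to $W$. We embed $\SL(W)$ in $G$ through its action on $W\oplus W'$. Let $U(W)\leq G$ be the group of isometries that are trivial on $W$ and on $W^\perp/W$, and let $N(W)$ be the central subgroup of those that are trivial on $W^\perp$. An element of $U(W)$ sends $f_i$ to $f_i+v_i+\sum_jz_{ij}e_j$ with $v_i\in V_0$, and
\[
U(W)/N(W)\cong V_0^a\cong\Hom(V_0,W).
\]

The group $N(W)$ consists of the symmetric, skew-Hermitian or alternating matrices $(z_{ij})$, in the symplectic, unitary and orthogonal cases respectively. Its characters are therefore indexed by the quadratic, skew-Hermitian or alternating forms $\beta$ on $W$. Let $B_\beta$ be the sesquilinear form attached to $\beta$. The \emph{rank} of $\beta$ is that of $B_\beta$, and we call $\beta$ non-degenerate if $B_\beta$ is. With a suitable normalization, matrix multiplication gives the following.
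\begin{itemize}
\item[(U1)] Restricting a character to $N(A)$, for $A\leq W$, amounts to restricting the form to $A$.
\item[(U2)] Let $A_1,A_2$ be spanned by disjoint sets of the $e_i$, and let $A_2'\leq W'$ be dual to $A_2$. The matrices supported on the two corresponding off-diagonal blocks form a subgroup $N(A_1,A_2)$, on which $\beta$ is given by $B_\beta|_{A_1\times A_2}$. It coincides with the subgroup $\Hom(A_2',A_1)$ of $\SL(A_1\oplus A_2')$.
\item[(U3)] The character $\beta$ of the commutator of $(v_i)$ and $(v_i')$ is obtained by applying $\mathbf e$ to the tensor product of $B_\beta$ and the form on $V_0$.
\end{itemize}

Suppose that $\beta$ is non-degenerate. By (U3), $U(W)$ has a unique irreducible character over $\beta$, the \emph{Heisenberg character}. It has degree $|V_0|^{a/2}$ and vanishes outside $N(W)$. The image of $\mathbb CU(W)$ in its endomorphism algebra is a direct sum of lines indexed by $V_0^a$.

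\subsection{Harish-Chandra theory}
Write $\HC_L^G$ for Harish-Chandra induction, which does not depend on the choice of parabolic subgroup. We use the following standard facts; see \cite{ca,gm}, and \cite{ze} for (H3).
\begin{itemize}
\item[(H1)] If $\lambda\in\irr(L)$ is cuspidal, then $\langle\HC_L^G\lambda,\HC_L^G\lambda\rangle$ is the order of the stabilizer $W_G(L,\lambda)$ of $\lambda$ in the relative Weyl group. Hence, if $W_G(L,\lambda)=W_M(L,\lambda)$ for a Levi subgroup $M\geq L$, then $\HC_M^G$ takes every constituent of $\HC_L^M\lambda$ to an irreducible character.
\item[(H2)] The Harish-Chandra restriction of a Steinberg character is a Steinberg character. In particular, the Steinberg character of $\SL(W)$ does not occur in $\pi_W^t$ for $t<\dim W-1$.
\item[(H3)] Irreducible characters of the groups $\GL_a(F)$ are labelled by families of partitions, one for each cuspidal character. Harish-Chandra induction multiplies the corresponding Schur functions.
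\end{itemize}

\begin{lemma}\label{cusp}
In the form case, let $\tau\in\irr(I(V))$ have no non-zero $U(W)$-fixed vector for any totally singular $W\neq0$. Then the $p$-part of $\tau(1)$ is at most $q^{O(n^{3/2})}$.
\end{lemma}

\begin{proof}
The constituents of $\tau$ on the connected group, which has index at most $2$, are cuspidal. A regular embedding preserves cuspidality and the $p$-parts of degrees. Under Lusztig's Jordan decomposition, a cuspidal character corresponds to a cuspidal unipotent character of a semisimple centralizer, and the two degrees have the same $p$-part \cite[\S2.6, \S3.2]{gm}. The simple factors of this centralizer are classical groups of ranks $\ell_i$ over fields $\mathbb F_{q^{d_i}}$, with $\sum d_i\ell_i\leq n$. By the degree formulas in \cite[\S13.7]{ca}, a cuspidal unipotent character of such a factor has degree with $p$-part at most $q^{d_i\,O(\ell_i^{3/2})}$.
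\end{proof}

For a character $\sigma$ of $\SL_b(F)$, put $\sigma^*(g)=\sigma({}^t\bar g^{-1})$. The bar is the field involution in the unitary case and is trivial otherwise.

\begin{lemma}\label{sigma}
Let $b\geq24$. Over every character of the centre of $\SL_b(F)$ there is a cuspidal $\sigma\in\irr(\SL_b(F))$ that is not $\GL_b(F)$-conjugate to $\sigma^*$.
\end{lemma}

\begin{proof}
Cuspidal characters of $\GL_b(F)$ correspond to Frobenius orbits of length $b$ of characters $\theta$ of $\mathbb F_{Q^b}^\times$. The central character is $\theta|_{F^\times}$, and at least $Q^{b-1}$ characters $\theta$ have a given restriction to $F^\times$. At most $bQ^{b/2}$ characters $\theta$ have a shorter orbit.

Suppose that a constituent $\sigma$ of the restriction to $\SL_b(F)$ is conjugate to $\sigma^*$. Then the two cuspidal characters of $\GL_b(F)$ differ by a linear character, so $\theta^{(q^i+1)(Q-1)}=1$ for some $0\leq i<2b$. Since $\gcd(q^i+1,Q^b-1)\leq Q^{b/2}+1$, we have excluded at most $5bQ^{b/2+1}<Q^{b-1}$ characters in all.
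\end{proof}

\section{Character covering in classical groups and the rank of a character}

We say that a character $\rho$ \emph{covers} $K$ if $c(\rho)=\irr(K)$. This property passes to subgroups of $K$ and to products $\rho\rho'$. By Mackey's formula, a product of characters induced from subgroups $K_1,\dots,K_s$ contains a character induced from $\bigcap K_i$. For characters of large degree we rely on the following result.

\begin{theorem}[Larsen--Tiep {\cite[\S8.2]{lt}}]\label{LT}
There is an absolute constant $C_0$ such that, for every finite simple group $S$ of Lie type, every product of irreducible characters of $S$ of total degree at least $|S|^{C_0}$ covers $S$.
\end{theorem}

\subsection{The permutation character on vectors}
The pointwise stabilizer of a subspace of dimension about $n/2$ is far from trivial. Nevertheless, every irreducible module has a vector fixed by such a subgroup.

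\begin{proposition}\label{perm}
There is an absolute constant $C_1$ such that, in the form case, $\pi_V^t$ covers $I(V)$ whenever $t\geq n/2+C_1\sqrt n$.
\end{proposition}

\begin{proof}
We treat all three types of form together, and consider two kinds of groups: $I(V)$, and the stabilizer $I(V)_e$ of a non-zero singular vector $e$. Let $\theta$ be an irreducible module for one of them. Let $t(\theta)$ be the least dimension of a subspace whose pointwise stabilizer fixes a non-zero vector of $\theta$; for $I(V)_e$ the subspace is required to contain $e$. Put
\[
\varepsilon(\theta)=2t(\theta)-\dim V,\qquad v(\theta)=\log_q\theta(1)_p .
\]
We must show that $\varepsilon(\theta)=O(\sqrt n)$. Note that every character $\rho$ has an irreducible constituent whose degree has $p$-part at most $\rho(1)_p$. We call such a constituent \emph{minimal}.

Let $n\geq8$. We claim that from $\theta$ we can move to an irreducible module $\theta'$ for another group of one of the two kinds, in such a way that the move is either
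\begin{itemize}
\item \emph{free}: $\varepsilon(\theta)\leq\varepsilon(\theta')$ and $v(\theta')\leq v(\theta)$, or
\item \emph{paid}: $\varepsilon(\theta)\leq\varepsilon(\theta')+2$ and $v(\theta')\leq v(\theta)-n/4$.
\end{itemize}
From $I(V)$ we move freely to a minimal constituent of the restriction to $I(V)_e$. From $I(V)_e$ we move to a smaller dimension, as follows. Write $V=\langle e,f\rangle\perp V_0$ and $I(V)_e=U\rtimes I(V_0)$, where $U=U(\langle e\rangle)$. The subgroup $N=N(\langle e\rangle)$ is central in $I(V)_e$.

\medskip
\textbf{Case I}: $U$ acts trivially. Take $\theta'=\theta|_{I(V_0)}$. Then $t(\theta)\leq1+t(\theta')$, and the move is free.

\medskip
\textbf{Case II}: $N$ acts trivially but $U$ does not. The characters of $U/N=\Hom(V_0,\langle e\rangle)$ are indexed by the vectors $w\in V_0$. So $\theta$ is induced from a module $\lambda_w\otimes\theta_1$ for $U\rtimes I(V_0)_w$, where $w\neq0$. Suppose that $w\in T\leq V_0$ and that $I(V_0)_T$ fixes a vector of $\theta_1$. Then the pointwise stabilizer of $\langle e\rangle+T$ fixes the same vector, because $\lambda_w$ is trivial on the elements of $U$ that fix $w$.

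If $w$ is singular, then taking $\theta'=\theta_1$ is a free move. Otherwise the orbit of $w$ consists of all vectors of a given non-zero norm, and its size has $p$-part at least $q^{n/2-2}$. Choose a non-degenerate plane of $V_0$ containing $w$, with orthogonal complement $V_1$ in $V_0$. Let $\theta'$ be a minimal constituent of $\theta_1|_{I(V_1)}$. Then $t(\theta)\leq3+t(\theta')$ and $\dim V_1=n-4$, so the move is paid.

\medskip
\textbf{Case III}: $N$ acts non-trivially, and $V$ is unitary, or symplectic with $q$ odd. By Clifford theory $\theta=\omega\otimes\theta_1$ as projective modules, where $\omega$ extends the Heisenberg module of degree $|V_0|^{1/2}$. Let $z\neq1$ be a scalar in $I(V_0)$, and normalize $\omega(z)$ to have finite order. Conjugation by $\omega(z)$ permutes the lines of $\End(\omega)$ indexed by $V_0$ and preserves only the line of scalars. Hence $|\operatorname{tr}\omega(z)|^2=1$.

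Since this trace is non-zero, $\omega(z)$ commutes with $\omega(I(V_0))$. Since it is a unit, some eigenspace $\omega_0$ of $\omega(z)$ has dimension prime to $p$. Let $\theta'$ be a minimal constituent of the $I(V_0)$-submodule $\omega_0\otimes\theta_1$. Then $v(\theta')\leq v(\theta)-(n-2)/2$. Adjoining $e$ and $f$ to a subspace of $V_0$ gives $t(\theta)\leq2+t(\theta')$. The move is paid.

\medskip
\textbf{Case IV}: $N$ acts non-trivially, and $V$ is symplectic with $q$ even. Now $U$ is abelian. Its characters over a given non-trivial character of $N$ correspond, $\Sp(V_0)$-equivariantly, to the quadratic forms on $V_0$ that polarize to the given form. So $\theta|_{\Sp(V_0)}$ is induced from an irreducible module $\theta'$ for an orthogonal group $\mathrm O^\pm(V_0)$. The index of this subgroup has $2$-part $q^{(n-2)/2}/2$. By Mackey's formula, if $\mathrm O^\pm(V_0)_T$ fixes a non-zero vector of $\theta'$, then $\Sp(V_0)_T$ fixes one of $\theta$. Thus $t(\theta)\leq2+t(\theta')$, and the move is paid. This proves the claim.

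\medskip
Let $E(x)$ be the maximum of $\varepsilon(\tau)$ over all $\tau\in\irr(I(V))$ with $\dim V\leq x$. Suppose that $\tau$ has non-zero $U(W)$-fixed vectors for some $W\neq0$, and let $\tau'$ be a constituent of $I(V_0)$ on them. Then $t(\tau)\leq\dim W+t(\tau')$, that is, $\varepsilon(\tau)\leq\varepsilon(\tau')$. So in computing $E(x)$ we may assume that $\tau$ satisfies the hypothesis of Lemma~\ref{cusp}, and hence $v(\tau)=O(n^{3/2})$.

For $n\geq16$, start from $\tau$ and make moves until we reach a full isometry group of dimension less than $n/2$. Each paid move made in dimension at least $n/2$ lowers $v$ by at least $n/8$, so there are $O(\sqrt n)$ of them. If the first group reached in dimension less than $n/2$ is a vector stabilizer, we finish by restricting to $I(V_0)$, which costs at most $2$ in $\varepsilon$. Therefore $E(x)\leq E(x/2)+O(\sqrt x)$, and so $E(x)=O(\sqrt x)$.
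\end{proof}

\subsection{The rank of a character}
The \emph{rank} $r(\rho)$ of a character $\rho$ of $G$ is the largest rank of a character occurring in its restriction to a subgroup $\Hom(V/A,A)$ in the linear case, or $N(W)$ in the form case. In the linear case, $r(\rho)\geq y$ if and only if a character with invertible $j$ occurs on a block subgroup $\Hom(A_2,A_1)$ with $\dim A_1=\dim A_2=y$. In all cases $r(\bar\rho)=r(\rho)$ and $r(\rho\rho')\leq r(\rho)+r(\rho')$. In the linear case $r(\pi_V)=1$.

\begin{lemma}\label{rank}
Let $n\geq20$, and let $\rho,\rho'$ be characters of $G$ of ranks $r,r'$.
\begin{enumerate}
\item If $r=0$, then $G$ acts trivially on $\rho$.
\item If $r+r'\leq n/4$, then $r(\rho\rho')=r+r'$.
\item If $s\leq\min(r,n/4)$ and $s$ is even or equal to $r$, then $\rho(1)\geq Q^{\kappa s(n-2s)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The kernel contains a non-central element, and $G$ is quasisimple.

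(2) In the form case, let $W$ be totally singular of dimension $r+r'$. All such subspaces are conjugate, so forms of ranks $r$ and $r'$ on $W$ occur in $\rho$ and $\rho'$. Using $\SL(W)$, we make the radicals of their sesquilinear forms complementary. Their sum is then non-degenerate. In the linear case take $\dim A=r+r'$, and make the kernels of the two maps $j$ complementary and their images independent.

(3) In the form case a non-degenerate form on an $s$-dimensional $W$ occurs, and hence so does a Heisenberg character of degree $Q^{s(n-2s)/2}$. In the linear case every injective $j:A\to V/A$ with $\dim A=s$ occurs.
\end{proof}

The next two lemmas concern special linear groups. The case $X=0$ of Lemma~\ref{level} is the known agreement of rank and level \cite{gh2,glt1}. We need it for stabilizers as well, and include the whole proof.

\begin{lemma}\label{indrank}
Let $W=Y\oplus W_1$ with $\dim Y=s$. Let $\theta$ be a character of $\SL(W)_Y$ whose restriction to $\SL(W_1)$ has rank at least $y$. If $2(s+y)\leq\dim W$, then $\ind_{\SL(W)_Y}^{\SL(W)}\theta$ has rank at least $s+y$.
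\end{lemma}

\begin{proof}
Choose independent subspaces $A_0,A_1,A_2$ of $W_1$ of dimensions $s,y,y$. The group $\Hom(Y\oplus A_2,A_0\oplus A_1)$ meets $\SL(W)_Y$ in $\Hom(A_2,A_0\oplus A_1)$, and the latter has a character of rank $y$ in $\theta$. By Mackey's formula all its extensions occur in the induced character. One of them has rank $s+y$.
\end{proof}

\begin{lemma}\label{level}
Let $W=X\oplus W_1$, and let $\theta$ be a character of $\SL(W)_X$ whose restriction to $\SL(W_1)$ has rank at most $y$. If $\dim W_1\geq5y+5$, then $c(\theta)\subseteq c(\pi_W^y)$.
\end{lemma}

\begin{proof}
We may assume that $\theta$ is irreducible and that the rank is exactly $y$.

Suppose first that $X=0$, and put $a=\dim W$. Take a subspace $A_1$ of dimension $y$ and an injective $j$ that occurs on $\Hom(W/A_1,A_1)$, with eigenspace $E$. Write $W=A_1\oplus A_2\oplus A_3$, where $A_2$ lifts the image of $j$. Then $\SL(W)_{A_1+A_2}$ preserves $E$. Suppose that a root subgroup $\Hom(L_2,L_1)$ of $\SL(A_3)$ acts non-trivially on $E$. Then a block triangular character of rank $y+1$ occurs on $\Hom(A_2\oplus L_2,A_1\oplus L_1)$, which is impossible. So $\SL(A_3)$ acts trivially on $E$, and hence so does its normal closure $\SL(W)_{A_1+A_2}$. Thus the least $t$ with $\theta\in c(\pi_W^t)$ is at most $2y$.

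If $t>0$, let $\tilde\theta\in\irr(\GL(W))$ be a constituent of $\pi_W^t$ lying over $\theta$. It is not in $c(\pi_W^{t-1})$, so it occurs in $\HC(\sigma\otimes1_{\GL_{a-t}})$ for some $\sigma\in\irr(\GL_t(F))$. Let $\mu$ be the partition that $\sigma$ attaches to the trivial cuspidal character. By (H3) and the Pieri rule, the constituents of this induced character are obtained by replacing $\mu$ with a partition $\nu$ such that $\nu/\mu$ is a horizontal strip of size $a-t$. Then $\nu_1\geq a-t$, with equality for at most one $\nu$. Deleting the first row of $\nu$ shows that the corresponding constituent lies in $c(\pi_W^{a-\nu_1})$. So every constituent other than $\tilde\theta$ has rank less than $t$. The induced character itself has rank at least $t$, since a $t\times t$ block subgroup meets the parabolic subgroup trivially. Hence $t\leq r(\theta)=y$.

For general $X$ we use induction on $y$. We have $\SL(W)_X=\Hom(W_1,X)\rtimes\SL(W_1)$. If the normal subgroup acts trivially, the first part applies, because $\pi_{W/X}$ is contained in $\pi_W$. Otherwise $\theta=\ind(\lambda\otimes\theta_1)$, where $\lambda$ corresponds to a map $X\to W_1$ with image $Y$ of dimension $s\geq1$, and $\theta_1\in\irr(\SL(W_1)_Y)$. The restriction of $\theta$ to $\SL(W_1)$ is induced from $\theta_1$.

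Apply Lemma~\ref{indrank}, first to a $(y+1)$-dimensional subspace of $Y$ if there is one, and then to $Y$. We find that $s\leq y$, and that $\theta_1$ has rank at most $y-s$ on the special linear group of a complement of $Y$. By induction $\theta_1\in c(\pi_{W_1}^{y-s})$, so $\theta$ occurs in $\ind(\lambda\otimes1)\,\pi_W^{y-s}$. The irreducible character $\ind(\lambda\otimes1)$ occurs in $\pi_W^s$, because $\lambda\otimes1$ is trivial on the pointwise stabilizer of $Y$.
\end{proof}

We return to the form case. For a form $\beta$ on $W$, let $W_\beta$ be the radical of $B_\beta$, except that for a quadratic form we keep only the vectors of the radical on which $\beta$ vanishes. If $\beta$ has rank $i$, then $W_\beta$ has codimension $i+d$, where $d\in\{0,1\}$. The value $d=1$ is possible only for symplectic groups with $q$ even. Choose a complement $W_2$ of $W_\beta$. Then $\SL(W_\beta)$, acting trivially on $W_2$, fixes $\beta$ and so acts on the $\beta$-eigenspace $E_\beta$ of any $G$-module.

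\begin{lemma}\label{key}
Let $\rho$ have rank $r\leq n/100$, and let $\beta$ occur in $\rho$, with $i$ and $d$ as above. If the $\SL(W_\beta)$-module $E_\beta$ has rank $y$, then $i+2d+2y\leq r$.
\end{lemma}

\begin{proof}
There are independent subspaces $A_1,A_2\leq W_\beta$ of dimension $y$ and a vector in $E_\beta$ on which $\Hom(A_2,A_1)$ acts by a character of rank $y$. Let $A_2'\leq W'$ be dual to $A_2$, with respect to a basis of $W$ adapted to $W_2,A_1,A_2$. Then $W^\sharp=W_2\oplus A_1\oplus A_2'$ is totally singular. By (U2), our vector is an eigenvector for the subgroup $N(W_2\oplus A_1)\times N(A_1,A_2')$ of $N(W^\sharp)$.

So a form $\beta^\sharp$ on $W^\sharp$ occurs that agrees with $\beta$ on $W_2\oplus A_1$ and pairs $A_1$ perfectly with $A_2'$. The subspace $A_1\oplus A_2'$ is non-degenerate for $\beta^\sharp$, and its orthogonal complement is isometric to $W_2$. Thus $\beta^\sharp$ has rank $i+2y$, which proves the lemma when $d=0$.

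Suppose that $d=1$, and choose $e$ in the radical of $B_{\beta^\sharp}$ with $\beta^\sharp(e)\neq0$. As $\dim W^\sharp\leq r+1$, the space $V_0$ attached to $W^\sharp$ is non-zero. For $w\in V_0$, the map $u_w:x\mapsto x+(x,e)w+(x,w)e$ commutes with $N(W^\sharp)$. Also $u_wu_{w'}u_{w+w'}^{-1}$ is the transvection $x\mapsto x+(w,w')(x,e)e$. So the $u_w$ generate a group containing $N(\langle e\rangle)$, and some $u_w$ acts non-trivially on $E_{\beta^\sharp}$. Hence an extension of $\beta^\sharp$ to $W^\sharp\oplus\langle w\rangle$ occurs that pairs $e$ non-trivially with $w$. Its rank is $i+2y+2$.
\end{proof}

\begin{proposition}\label{degree}
If $\chi\in\irr(G)$ has rank $r$ with $1\leq r\leq n/100$, then
\[
\kappa r(n-2r)\leq\log_Q\chi(1)\leq\kappa rn+O(r^2).
\]
\end{proposition}

\begin{proof}
The lower bound is Lemma~\ref{rank}(3), and the upper bound in the linear case follows from Lemma~\ref{level}. Assume that we are in the form case.

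We first find a character $\Phi$ containing $\chi$ with $|\Phi(g)|\leq\pi_V(g)^{3r}$ for all $g\in G$. Take a non-degenerate $\beta$ on an $r$-dimensional $W$ that occurs in $\chi$. Let $H=G_{W\oplus W'}$, which is the quasisimple classical group on $V_0$. As an $H$-module, $\End(E_\beta)=\mathcal A\otimes\mathcal C$, where $\mathcal A$ is the image of $\mathbb CU(W)$ and $\mathcal C$ is its commutant. This module lies in $\chi\bar\chi$, so it has rank at most $2r$.

The module $\mathcal A$ is a sum of lines permuted by $H$ as the points of $V_0^r$. Choose a totally singular $T\leq V_0$ of dimension $2r$, and a point $x\in V_0^r$ such that $T_0=T\cap x^\perp$ has dimension $r$. The stabilizer of $x$ in $N(T)$ is $N(T_0)$. So all extensions to $T$ of some form on $T_0$ occur in $\mathcal A$, and one of them is non-degenerate. Hence $r(\mathcal A)=2r$, and Lemma~\ref{rank} shows that $H$ acts trivially on $\mathcal C$.

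It follows that $E_\beta$ has an $H$-stable irreducible $U(W)$-submodule. Its character $\theta$ on $H$ satisfies $|\theta(h)|^2=\operatorname{tr}(h\mid\mathcal A)\leq\pi_V(h)^r$. An element $g$ fixes at most $\pi_V(g)^{2r}$ cosets of $H$, so $\Phi=\ind_H^G\theta$ has the required property.

Now let $W$ be a maximal totally singular subspace, of dimension $a\leq n/2$. Let $\beta$ occur in $\chi$, with invariants $i$ and $d$, and put $L=\SL(W_\beta)$. By Lemma~\ref{key} we have $i+d\leq r$, so $\pi_V\leq Q^{2r+2}\pi_{W_\beta}^2$ pointwise on $L$. Since $\dim W_\beta>12r$, the number of $L$-orbits on $W_\beta^{12r}$ is the number of subspaces of $F^{12r}$. Therefore the composition length of $E_\beta$ as an $L$-module is at most
\[
\langle\Phi,\Phi\rangle_L\leq\langle\pi_V^{6r},1\rangle_L\leq Q^{O(r^2)}.
\]
By Lemmas~\ref{key} and~\ref{level}, each composition factor has degree at most $Q^{a(r-i-2d)/2}$. There are at most $Q^{a(i+d)+r^2}$ forms with given $i$ and $d$. Summing over $i\leq r$ and $d$, we obtain $\chi(1)\leq Q^{ar+O(r^2)}$.
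\end{proof}

\section{Proof of Theorem~\ref{T1} and Theorem~\ref{T2}}

Throughout this section, $n$ is larger than a suitable absolute constant unless we say otherwise. We show that a product of characters of small rank begins to cover $S$ when the sum of the ranks passes $n$. We start with the obstruction.

\begin{proposition}\label{lower}
There is $\psi_0\in\irr(S)$ with the following property. If $\chi_1,\dots,\chi_k\in\irr(S)$ have ranks $r_j\leq n/100$ and $\sum r_j<n-4$, then $\psi_0\notin c(\chi_1\cdots\chi_k)$.
\end{proposition}

\begin{proof}
In the linear case the Steinberg character will do, by Lemma~\ref{level} and (H2).

In the form case, let $W$ be a maximal totally singular subspace. The Steinberg character of $\SL(W)$, inflated to $N(W)\rtimes\SL(W)$, is trivial on the scalars in this group. So it occurs in the restriction of some $\psi_0\in\irr(S)$. We show that it does not occur among the $N(W)$-fixed vectors of $\chi_1\cdots\chi_k$. That space is the sum of the subspaces
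\[
E=E_{\beta_1}\otimes\cdots\otimes E_{\beta_k},\qquad\beta_1+\dots+\beta_k=0,
\]
where $E_{\beta_j}$ is an eigenspace in $\chi_j$. Fix such an $E\neq0$, and let $i_j,d_j,y_j$ be the numbers attached to $\beta_j$ in Lemma~\ref{key}.

Let $X_j\leq W^*$ be the annihilator of $W_{\beta_j}$, and let $X=\sum X_j$. The group $\SL(W^*)_{X_j}$ fixes $\beta_j$. Rank and $\pi_W$ are unchanged on passing to the dual space. So by Lemma~\ref{level}, the constituents of $E_{\beta_j}$ under this group lie in $c(\pi_W^{y_j})$. The $\SL(W)$-module generated by $E$ is a quotient of the module induced from $E$, viewed as an $\SL(W^*)_X$-module. Its constituents therefore lie in $c(\pi_W^t)$, where $t=\dim X+\sum y_j$.

Since $\sum\beta_j=0$, the diagonal image of $W$ in the orthogonal sum of the non-degenerate spaces $W/\operatorname{rad}B_{\beta_j}$ is totally isotropic. Its dimension is thus at most $\frac12\sum i_j$, and so $\dim X\leq\sum(i_j/2+d_j)$. Lemma~\ref{key} gives $t\leq\frac12\sum r_j<\dim W-1$, and (H2) finishes the proof.
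\end{proof}

For the converse we use a device familiar from the study of base sizes (compare \cite{hlm}).

\begin{lemma}\label{five}
A vector space of even dimension $b$ has five subspaces of dimension $b/2$ whose common stabilizer consists of scalars.
\end{lemma}

\begin{proof}
In $Y\oplus Y$, take the two summands and the graphs of $1$, $J$ and ${}^tJ$, where $J$ is a nilpotent Jordan block on $Y$. An element that stabilizes them has the form $g\oplus g$, where $g$ commutes with $J$ and ${}^tJ$. These two matrices generate $\End(Y)$.
\end{proof}

\begin{lemma}\label{induced}
Let $b$ be a multiple of $4$ with $24\leq b\leq n/400$. Let $\rho_1,\dots,\rho_{12}$ be characters of $G$ whose ranks lie between $2b+2$ and $3b$. Then $\rho_1\cdots\rho_{12}$ contains a character that is Harish-Chandra induced from the stabilizer of a subspace $X^+$ with $b\leq\dim X^+\leq37b$. In the form case $X^+$ is totally singular.
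\end{lemma}

\begin{proof}
Let $X$ be a subspace of dimension $b$, totally singular in the form case, and let $U$ be the unipotent radical of its stabilizer. We claim that the $U$-fixed vectors of $\rho=\rho_1\cdots\rho_{12}$ contain an $\SL(X)$-module induced from a central subgroup.

In the linear case every injective $j:X\to V/X$ occurs in each $\rho_i$. The product of the eigenspaces for $j,-j,\dots,j,-j$ is fixed by $U$, and $\SL(X)$ permutes these products freely. This gives the claim.

In the form case a non-degenerate form of dimension at least $2b+2$ has a hyperbolic subspace of dimension $2b$. This subspace contains an isometric copy of every form of dimension $b$. Since $G$ is transitive on the ordered bases of totally singular $b$-spaces, every form on $X$ occurs in each $\rho_i$. Choose a non-degenerate form $\beta_0$ on $X$, and forms $\beta_1,\dots,\beta_5$ whose radicals are the subspaces of Lemma~\ref{five}. Consider the product of the eigenspaces for $\beta_0,-\beta_0,\dots,\beta_5,-\beta_5$. Its character on $U$ is trivial on $N(X)$, and it vanishes outside $N(X)$ because of the first factor. So it has non-zero $U$-fixed vectors. The stabilizer of this tuple of forms in $\SL(X)$ is central, and the claim follows.

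By the claim and Lemma~\ref{sigma}, some $\psi\in c(\rho)$ has a cuspidal character $\sigma$ of $\SL(X)$ among its $U$-fixed vectors, where $\sigma$ is not $\GL(X)$-conjugate to $\sigma^*$. Let $(L,\lambda)$ be the cuspidal support of $\psi$. We may assume that $X$ is one of the blocks of $L$ and that $\lambda$ lies over $\sigma$. Note that $r(\psi)\leq36b$.

In the linear case, let $X^+$ be the sum of the blocks of $L$ of dimension $b$. By Lemma~\ref{level} we have $\psi\in c(\pi_V^{36b})$. So at least $n-36b$ blocks have dimension $1$, and $\dim X^+\leq36b$.

In the form case the totally singular blocks come in dual pairs $Y,Y'$. Say that $Y$ has type $\sigma$ if $\lambda|_{\SL(Y)}$ contains $\sigma$ under some isomorphism $Y\cong X$. By the choice of $\sigma$, the blocks $Y$ and $Y'$ do not both have type $\sigma$. So the sum $X^+$ of the blocks of type $\sigma$ is totally singular.

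In both cases $W_G(L,\lambda)$ permutes the blocks and preserves the set of those that make up $X^+$. By (H1), $\psi$ is Harish-Chandra induced from the stabilizer of $X^+$. In the form case this stabilizer meets $N((X^+)')$ trivially. So every form on $(X^+)'$ occurs in $\psi$, and $\dim X^+-1\leq r(\psi)\leq36b$.
\end{proof}

\begin{proposition}\label{upper}
There is an absolute constant $C_2$ with the following property. Let $\chi_1,\dots,\chi_k\in\irr(S)$ have ranks $r_j\leq r$, where $1\leq r\leq n/2000$. Put $m=r$ in the linear case and $m=r+\lceil\sqrt n\rceil$ in the form case. If $\sum r_j\geq n+C_2m$, then $\chi_1\cdots\chi_k$ covers $S$.
\end{proposition}

\begin{proof}
Put $b=4\lceil m/2\rceil+24$, so that $2m\leq b\leq n/400$. Let $W$ be a subspace of dimension $b$. In the linear case write $V=W\oplus V_0$, and let $K$ consist of the elements of $G$ that preserve $V_0$ and act on $W$ as a scalar $\zeta(g)$. In the form case take $W$ totally singular, and let $K$ consist of the elements of $G$ that act on $W\oplus W'$ as a scalar $\zeta(g)$. The map $g\mapsto\zeta(g)^{-1}g|_{V_0}$ embeds $K/Z(G)$ in $\GL(V_0)$ or $I(V_0)$, respectively. We let $K$ act on $V_0$ through this map.

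We divide the factors into two sets. The product of the first will contain a character induced from a subgroup of $K$, and the product of the second will cover $K/Z(G)$.

\medskip
\textbf{Step 1}: By Lemma~\ref{rank}(2), we can form $14\cdot12$ disjoint subproducts with ranks between $2b+2$ and $3b$. This uses factors of total rank at most $504b$. Lemma~\ref{induced} then gives fourteen characters induced from stabilizers of subspaces of dimensions between $b$ and $37b$. We may replace each subspace by any $G$-conjugate.

Let $Y$ be a subspace of dimension at most $b$, totally singular in the form case. Any two of our subspaces can be placed so that they intersect in $Y$. In the form case we do this for the five subspaces of $W$ given by Lemma~\ref{five}, for $W'$, and for $\langle e_1+f_2\rangle$. An element of $G$ that stabilizes these seven subspaces lies in $K$.

In the linear case we do it for the five subspaces of $W$. We induce two further characters from opposite parabolic subgroups, which stabilize subspaces of codimension at least $b$, and place these subspaces so that their sum is $V_0$. Again the common stabilizer lies in $K$.

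Hence the product of the factors used so far contains a character $\ind_{K_1}^G\theta$ with $Z(G)\leq K_1\leq K$.

\medskip
\textbf{Step 2}: Let $\rho$ be the product of the remaining factors. We show that $\rho$ covers $K/Z(G)$.

In the linear case, let $Y_j\leq V_0$ be any subspace of dimension $r_j$. A map $W\to V/W\cong V_0$ with image $Y_j$ occurs in $\chi_j$. As $K$ permutes the eigenspaces, $\chi_j|_K$ contains a character induced from $K_{Y_j}$. If $C_2$ is large, the remaining ranks add up to at least $n$, and we can choose the $Y_j$ to span $V_0$. Then $\rho|_K$ contains a character induced from $Z(G)$, which is the regular character of $K/Z(G)$.

In the form case, group the remaining factors into subproducts with ranks between $m$ and $2m$, leaving out factors of total rank less than $m$. A subproduct of rank $s$ contains a hyperbolic form $\beta$ on a subspace $A_1\oplus A_2$ of $W$, where $A_1,A_2$ are totally singular for $\beta$ and have dimension $t\geq s/2-1$. We may assume that they are spanned by basis vectors $e_i$. Let $V_1\supseteq V_0$ be the orthogonal complement of $A_1\oplus A_2\oplus A_1'\oplus A_2'$.

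Let $U_i$ be the group $U(A_i)$ formed in the space $(A_i\oplus A_i')\perp V_1$. Since $\beta$ vanishes on $A_i$, the group $U_i$ acts on $E_\beta$ through $\Hom(V_1,A_i)$. By (U3), commutators pair these two abelian groups perfectly. Therefore, if $M$ is the space of $U_1$-fixed vectors in $E_\beta$, then $M\neq0$ and
\[
E_\beta=\bigoplus_{u\in\Hom(V_1,A_2)}uM .
\]
The group $K$ fixes $\beta$ and normalizes $U_1$ and $U_2$. So as a $K$-module $E_\beta\cong\pi_{V_1}^t\otimes M$, which contains $\pi_{V_0}^t\otimes M$.

Since $s\geq\sqrt n$, we have $t\geq\frac s2(1-2/\sqrt n)$. Multiplying the subproducts, we find that $\rho|_K$ contains the product of $\pi_{V_0}^{T}$ with a character of $K/Z(G)$, where
\[
T\geq\tfrac12\Bigl(1-\frac2{\sqrt n}\Bigr)\Bigl(\sum r_j-504b-m\Bigr)\geq\frac n2+C_1\sqrt n
\]
if $C_2$ is large. By Proposition~\ref{perm}, $\rho$ covers $K/Z(G)$.

\medskip
It follows that $\theta\cdot\rho|_{K_1}$ covers $K_1/Z(G)$. By Frobenius reciprocity, the character $\rho\cdot\ind_{K_1}^G\theta=\ind_{K_1}^G(\theta\cdot\rho|_{K_1})$ covers $S$.
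\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T2}}]
There is an absolute constant $c_0>0$ such that, if $\Delta<|S|^{c_0}$, then $S$ is a classical group as in Sect.~2, its dimension $n$ is as large as was required above, and $r=\max_jr(\chi_j)\leq n/2000$. Indeed, in bounded rank every non-trivial character degree is at least a fixed positive power of $|S|$ by \cite{ls}, and the bound on $r$ follows from Lemma~\ref{rank}(3) and \eqref{order}.

If $\Delta\geq|S|^{c_0}$ and $C$ is large, then (1) follows from Theorem~\ref{LT} and (2) is vacuous. So assume that $\Delta<|S|^{c_0}$, and put $\Sigma=\sum_jr(\chi_j)$. Proposition~\ref{degree} gives
\[
\kappa(n-2r)\Sigma\leq\log_Q\Pi(1)\leq\kappa\bigl(n+O(r)\bigr)\Sigma,\qquad\log_Q\Delta\geq rn/4 .
\]
Combine this with \eqref{order}, and recall that $\ell\leq n$. For $C$ large, the hypothesis of (1) gives $\Sigma\geq n+C_2m$, and Proposition~\ref{upper} applies. The hypothesis of (2) gives $\Sigma<n-4$, and Proposition~\ref{lower} applies.
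\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T1}}]
Apply Theorem~\ref{T2} to $\Pi=\chi^k$. By (2), the character $\psi_0$ lies in no $c(\chi^k)$ with $1\leq k\leq R-C$. After enlarging $C$, this gives the lower bound for the diameter. By (1),
\[
\ccn(\chi;S)\leq R+CR/\sqrt\ell+C+1,
\]
and the term $CR/\sqrt\ell$ can be omitted for $\PSL_n(q)$. Finally, $R=O(\ell)$ by \cite{ls}, so $R/\sqrt\ell=O(\sqrt R)$.
\end{proof}

\section{Proof of Theorem~\ref{T3}}

For the second part we need the first occurrence of cuspidal unipotent characters in the theta correspondence. Recall that for $q$ odd, the Weil representation of the dual pair $(\Sp(V),\mathrm O_{2k}^+(q))$ restricts to $\pi_V^k$ on $\Sp(V)$.

\begin{theorem}[Adams--Moy \cite{am}]\label{AM}
Let $d$ be odd, let $n=2d(d+1)$, and let $q$ be odd and sufficiently large. The cuspidal unipotent character of $\Sp_n(q)$ first occurs in the tower of split even orthogonal groups $\mathrm O_{2k}^+(q)$ at $k=(d+1)^2$.
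\end{theorem}

\begin{proof}[\textbf{Proof of Theorem~\ref{T3}}]
(1) The least non-trivial character degree of $S$ is $q^{n/2+O(1)}$ if $S$ is symplectic with $q$ odd, and $q^{n+O(1)}$ otherwise \cite{tz}. By \eqref{order}, the largest value of $R$ is therefore $n+O(1)$ in the linear, unitary and odd symplectic cases, and $n/2+O(1)$ in the others. Now apply Theorem~\ref{T1}.

(2) Take $n$ and $q$ as in Theorem~\ref{AM}, and let $S=\PSp_n(q)$. The action of $S$ on the one-dimensional subspaces of $V$ has rank $3$. So its permutation character has an irreducible constituent $\chi$ with $q^{n-1}/2\leq\chi(1)\leq q^n$, and for this character $R=n/2+O(1)$. The cuspidal unipotent character is trivial on the centre, and $c(\chi^k)\subseteq c(\pi_V^k)$. By Theorem~\ref{AM}, its distance from the trivial character in $\mathcal M(S,\chi)$ is at least
\[
(d+1)^2=\frac n2+d+1\geq R+\sqrt R-O(1).\qedhere
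\]
\end{proof}

\end{document}
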